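\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\p{\partial}
\def\MM{\mathfrak M}
\def\Hess{\operatorname{Hess}}
\def\Lip{\operatorname{Lip}}
\def\div{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}

\title{Quantitative Stability of Gel'fand's Inverse Problem for Collapsing Manifolds with Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit modulus of continuity for Gel'fand's inverse spectral problem. It is uniform over all closed $n$-manifolds with sectional curvature at least $-1$ and diameter at most $D$, and over their measured Gromov-Hausdorff limits. If finitely many eigenvalues and values of eigenfunctions in a small ball agree up to an error $\delta$, then the two spaces are within $C(\log_{n+1}\delta^{-1})^{-c}$ of each other, singular sets and measures included. Here $\log_j$ is the $j$-fold logarithm. When at most $m$ dimensions collapse, $m+2$ logarithms suffice. The main step is a quantitative form of Tataru's unique continuation theorem that needs neither an upper curvature bound nor a lower volume bound.
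\end{abstract}

\section{Introduction}

Fix $n\ge2$ and $D\ge1$. Let $\MM(n,D)$ be the class of closed connected smooth Riemannian manifolds with
\begin{equation}\label{class}
\dim M=n,\qquad \sec_M\ge-1,\qquad \operatorname{diam}M\le D,
\end{equation}
each carrying its volume measure $\mu$ normalized to have mass one. Let $\overline\MM(n,D)$ be its closure in the measured Gromov-Hausdorff topology, with the one-point space removed.

An element $(X,\mu)$ of the closure is an Alexandrov space of dimension at most $n$. Its singular points can be dense, and in distance coordinates its metric tensor is in general only of bounded variation \cite{P}. It has a self-adjoint Laplacian \cite{CC3}. We write $0=\lambda_0<\lambda_1\le\cdots$ for the eigenvalues of $-\Delta$, and $\phi_0=1,\phi_1,\dots$ for real orthonormal eigenfunctions.

\begin{problem}
How accurately is $(X,\mu)$ determined by finitely many eigenvalues and finitely many values of eigenfunctions in a ball $B(p,r_0)$, all given with errors?
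\end{problem}

For smooth manifolds, uniqueness from exact data follows from the boundary control method \cite{BK} and Tataru's theorem \cite{T}. In classes with two-sided curvature bounds and a lower bound on the injectivity radius, continuity was proved in \cite{AKKLT} and double logarithmic estimates in \cite{BKL,BILL}. Kurylev, Lassas, Lu and Yamaguchi \cite{KLLY} allowed collapse under a two-sided sectional curvature bound and obtained continuity without a rate.

Lassas, Lu and Yamaguchi \cite{LLY} then proved a triple logarithmic estimate when one dimension collapses and three derivatives of the curvature are also bounded. Their constants depend on the limit orbifold, and a neighborhood of its singular set is left out. Honda and Lu \cite{HL} proved uniqueness for RCD spaces whose regular part is a Lipschitz Riemannian manifold, and continuity for non-collapsed manifolds with two-sided Ricci bounds. They ask what happens under a one-sided bound. All of these works use unique continuation for metrics that are at least Lipschitz, and such regularity is not available under \eqref{class}; see also \cite{DZ}.

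\begin{definition}\label{close}
The spectral data of $X$ on $B(p,r_0)$ and of $X'$ on $B(p',r_0)$ are \emph{$\delta$-close} if there are finite families $(x_l)$ and $(x'_l)$, $\delta$-dense in the two balls, such that for some choice of eigenfunctions
$$|\lambda_j-\lambda_j'|\le\delta,\qquad |\phi_j(x_l)-\phi'_j(x'_l)|\le\delta\qquad\text{for all $l$ and all } j\le\delta^{-1}.$$
\end{definition}

The distances between the points $x_l$ are not part of the data. We write $d_{mGH}(X,X')\le\e$ if there are Borel maps in both directions with distortion at most $\e$ and $\e$-dense image, each carrying one measure to within Prokhorov distance $\e$ of the other. Let $\mathcal N_X(\eta)$ be the largest cardinality of an $\eta$-separated subset of $X$. For $0\le m\le n-1$ and $v>0$, the condition
\begin{equation}\label{Vm}
\mathcal N_X(\eta)\ge v\,\eta^{m-n}\qquad(0<\eta\le1)
\end{equation}
says that at most $m$ dimensions collapse. If $\dim X=n-m$, it holds with $v=c(n)\operatorname{Vol}_{n-m}(X)$ by Bishop's inequality. We write $\log_j$ and $\exp_j$ for the $j$-fold iterates of $\log$ and $\exp$.

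\begin{theorem}\label{main}
For every $r_0>0$ there are $C,c,\delta_0>0$, depending only on $n,D,r_0$, with the following property. If the spectral data of $X,X'\in\overline\MM(n,D)$ on balls of radius $r_0$ are $\delta$-close and $\delta<\delta_0$, then
$$d_{mGH}(X,X')\le C\big(\log_{n+1}\delta^{-1}\big)^{-c}.$$
If both spaces satisfy \eqref{Vm}, then $\log_{n+1}$ can be replaced by $\log_{m+2}$, and $\delta_0$ depends also on $v$.
\end{theorem}

For $m=0$ this is the double logarithmic rate of \cite{BKL}, assuming only lower bounds on curvature and volume and an upper bound on the diameter. For $m=1$ it is the triple logarithmic rate of \cite{LLY}, with uniform constants, with the singular set and the measure included, and with no upper bound on the curvature or its derivatives. Letting $\delta\to0$ shows that the complete data determine every space in $\overline\MM(n,D)$. We do not claim that the number of logarithms is optimal, and we do not treat a lower bound on the Ricci curvature alone.

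Theorem \ref{main} is deduced in Section \ref{sec-rec} from the following unique continuation estimate.

\begin{theorem}\label{uc}
There are $C,\e_0>0$, depending only on $n,D$, with the following property. Let $X\in\overline\MM(n,D)$, $p\in X$, $T>0$ and $0<\e<\e_0$. Let $u(t)=\cos(t\sqrt{-\Delta})f$, where $\|(1-\Delta)^{n+1}f\|_{L^2}\le1$. If
$$|u|\le 1/\exp_{n+1}(\e^{-C})\quad\text{on } B(p,\e)\times[-T,T],$$
then $|f(z)|\le C\e$ whenever $d(p,z)\le T$. Under \eqref{Vm}, $\exp_{n+1}$ can be replaced by $\exp_{m+2}$, and $\e_0$ depends also on $v$.
\end{theorem}

The proof runs as follows. Distance coordinates $x$ have unbounded Hessians, but these Hessians are dominated by that of a single function $\Psi$ with small gradient. Section \ref{sec-pre} finds such coordinates, with very small fibers, along suitable geodesics. In Section \ref{sec-carl} we put a large multiple of $\Psi$ into the Carleman weight. The weight then localizes solutions to ellipsoids on which $\Psi$ is almost affine. Section \ref{sec-avg} shows that the metric is almost constant on these ellipsoids, in an anisotropic sense, and removes the fibers by averaging. Section \ref{sec-uc} passes to the wave equation with the sharp speed.

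Several ideas come from earlier work. The use of concave functions to control distance coordinates is Perelman's \cite{P}. Localization to convex sets and weights adapted to the coefficients appear in Wolff \cite{W} and Koch--Tataru \cite{KT}. Our local norms are H\"ormander's \cite{H}, used as in Haberman--Tataru \cite{HT}. We regularize the weight by the entropic barrier construction \cite{BE}. The passage from waves to an elliptic equation goes back to Robbiano \cite{R}, the complex analytic step to \cite{T}, and its iteration at finite frequency to \cite{BKL,LL}.

\section{Preliminaries}\label{sec-pre}

Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n,D$ and may change from line to line.

\subsection{Analysis on the limit spaces}

The following facts hold on every $X\in\overline\MM(n,D)$; see \cite{CC3,AGS,HL}. First,
\begin{equation}\label{eig}
\mu(B(z,\rho))\ge c\rho^n\ \ (\rho\le1),\qquad \lambda_j\ge cj^{2/n},\qquad \|\phi_j\|_\infty+\Lip\phi_j\le C(1+\lambda_j)^{(n+2)/4}.
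\end{equation}
The operator $\cos(t\sqrt{-\Delta})$ has propagation speed at most one. If $M_i\to X$, the eigenvalues converge, and along a subsequence each eigenfunction converges uniformly, the limits forming an eigenbasis of $X$. For $s\le c$, the heat semigroup satisfies $\Lip P_sh\le C\Lip h$, $|P_sh-h|\le C\sqrt s\Lip h$, and
\begin{equation}\label{BL}
2s(1-Cs)(\Lip P_sh)^2\le\sup\big(P_s(h^2)-(P_sh)^2\big)\le2s(1+Cs)(\Lip h)^2.
\end{equation}

We call $M\in\MM(n,D)$ \emph{$k$-thick at scale $\eta\le1$} if $\mathcal N_M(\eta)\ge C_*\eta^{1-k}$, where $C_*=C_*(n,D)$ is a large fixed constant. By the Bishop-Gromov inequality, $M$ is never $(n+1)$-thick.

\subsection{Charts with small fibers}

\begin{definition}
A \emph{$(k,\theta)$-chart} on a ball $B=B(z_0,r)$ of a manifold consists of smooth maps $x:B\to\R^k$ and $\Psi:B\to\R$ such that $x(z_0)=0$ and, with $g^{ij}=\langle\nabla x_i,\nabla x_j\rangle$,
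\begin{equation}\label{chart}
\|(g^{ij})-I\|\le\theta,\qquad|\nabla\Psi|\le\theta,\qquad\Hess(\Psi+\xi\cdot x)\ge-\theta/r\quad\text{for all }|\xi|\le1.
\end{equation}
It has \emph{width} at most $w$ if every fiber of $x$ has diameter at most $w$.
\end{definition}

We always assume $\theta\le c$. Charts can be rescaled, rotated, and restricted to smaller balls after translating $x$. For $h\in\R^k$, let $Z_h$ be the horizontal vector field with $dx(Z_h)=h$. Its squared length at $z$ is $g_z(h,h)$, where $g_z=(g^{ij}(z))^{-1}$.

Along a geodesic $\gamma$ in $B$ we have $|(x\circ\gamma)''|\le(\Psi\circ\gamma)''+\theta|\gamma'|^2/r$. If its length is at most $2r$, it follows that
\begin{equation}\label{straight}
|(x\circ\gamma)'(t)-(x\circ\gamma)'(0)|\le4\theta|\gamma'|.
\end{equation}
Lifting segments horizontally gives, for $z,z'\in B(z_0,r/5)$,
\begin{equation}\label{almost}
(1-\theta)|x(z)-x(z')|\le d(z,z')\le(1+\theta)|x(z)-x(z')|+w.
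\end{equation}

\begin{lemma}\label{construct}
Let $M\in\MM(n,D)$ and $0<\ell,a,\alpha\le1$. Let $p_i,q_i$, $1\le i\le k$, be at distance at least $\ell$ from $z_0$, with
$$d(p_i,z_0)+d(z_0,q_i)-d(p_i,q_i)\le\alpha^4\ell.$$
Suppose that unit directions $e_i$ of minimizing geodesics from $z_0$ to $p_i$ satisfy $|e_1\wedge\dots\wedge e_k|\ge a$. If $\theta=C\alpha^{1/2}a^{-2}$ is small, then $B(z_0,\alpha^4\ell)$ carries a $(k,\theta)$-chart.
\end{lemma}

\begin{proof}
Put $f_i=d(p_i,z_0)-d(p_i,\cdot)$ and $\bar f_i=d(q_i,z_0)-d(q_i,\cdot)$. On $B(z_0,\ell/2)$ these functions are $1$-Lipschitz with Hessian at least $-C/\ell$, and $f_i+\bar f_i\le\alpha^4\ell$. Riemannian convolution \cite{GW} makes them smooth, at the cost of arbitrarily small errors in these bounds and in their values.

On $B'=B(z_0,2\alpha^2\ell)$ we have $f_i+\bar f_i\ge-4\alpha^2\ell$. Following the geodesic in the direction of the gradient for time $\alpha\ell$ shows that $|\nabla(f_i+\bar f_i)|\le C\alpha$ on $B'$. Both summands are semiconvex. Hence the derivative of $f_i$ varies by at most $C\alpha$ along any minimizing geodesic in $B'$.

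Let $b_j=\exp_{z_0}(\alpha^2\ell e_j)$ and $z\in B(z_0,\alpha^4\ell)$, and let $e$ be a unit direction from $z$ to $b_j$. Then $\langle\nabla f_i(z),e\rangle=f_i(b_j)/(\alpha^2\ell)+O(\alpha)$. The case $i=j$ gives $|\nabla f_j(z)-e|\le C\alpha^{1/2}$. Comparing with the case $z=z_0$, we find
$$\langle\nabla f_i,\nabla f_j\rangle(z)=G_{ij}+O(\alpha^{1/2}),\qquad G_{ij}=\langle e_i,e_j\rangle.$$
Since $\|G^{-1}\|\le Ca^{-2}$, we can take $x=G^{-1/2}(f_1,\dots,f_k)$ and $\Psi=Ca^{-1}\sum_i(f_i+\bar f_i)$.
\end{proof}

\begin{lemma}\label{width}
Suppose $M$ is not $(k+1)$-thick at scale $\eta'$. Then any $(k,\theta)$-chart on $B(z_0,r)$, restricted to $B(z_0,r/10)$, has width at most $C\eta'^{1/(k+1)}$.
\end{lemma}

\begin{proof}
Let $a,b\in B(z_0,r/10)$ with $x(a)=x(b)$ and $d(a,b)=w>0$. Take $|y-x(a)|\le w/100$ and $t\in[w/4,w/2]$. The compact set $\{z\in x^{-1}(y):t\le d(a,z)\le2w\}$ contains a point near $b$, by horizontal lifting. Let $z$ minimize $d(a,\cdot)$ on this set.

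By \eqref{straight}, a unit direction $e$ from $z$ to $a$ has $|dx(e)|<1/2$. So $d(a,\cdot)$ decreases along the fiber in the direction of the vertical part of $e$, and therefore $d(a,z)=t$. Thus the image of the $C$-Lipschitz map $(x,d(a,\cdot))$ contains a ball of radius $cw$ in $\R^{k+1}$. This gives $\mathcal N_M(\eta')\ge c(w/\eta')^{k+1}$, whereas $\mathcal N_M(\eta')<C_*\eta'^{-k}$.
\end{proof}

\begin{lemma}\label{density}
If a $(k,\theta)$-chart on $B(z_0,r)$ has width at most $r/10$, then the density of $x_\#\mu$ on $\{|y|<r/2\}$ is constant up to a factor $1+C\theta$.
\end{lemma}

\begin{proof}
The fibers over this ball are closed submanifolds. Let $F$ be one of them and $\vec H$ its mean curvature vector, so that $\Delta_Fh=\tr_F\Hess h+\langle\vec H,\nabla h\rangle$. Put $q=\tr_F\Hess\Psi+\theta\dim F/r$. Taking $h=\xi\cdot x$ gives $|\vec H|\le2q$. Taking $h=\Psi$ and integrating gives
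$$\int_Fq\le C\theta r^{-1}\operatorname{Vol}F+2\theta\int_Fq.$$
Hence $\int_F|\vec H|\le C\theta r^{-1}\operatorname{Vol}F$. By the first variation formula, $\log\operatorname{Vol}x^{-1}(y)$ is $C\theta/r$-Lipschitz in $y$. The coarea formula finishes the proof.
\end{proof}

We need the following theorem of Colding and Naber \cite[Theorem 1.1]{CN}. There is $\vartheta=\vartheta(n)>0$ such that, for a unit speed minimizing geodesic $\gamma$ in $M\in\MM(n,D)$, parameters $t,t'$ at distance at least $a$ from its ends, and $r\le ca$,
\begin{equation}\label{CN}
d_{GH}\big(B(\gamma(t),r),B(\gamma(t'),r)\big)\le Ca^{-1}r|t-t'|^{\vartheta}.
\end{equation}

\begin{proposition}\label{geodesic}
Let $\eta\le c$ and $\eta'\le\eta^C$. Suppose $M$ is $k$-thick at scale $\eta$ and not $(k+1)$-thick at scale $\eta'$. For any $p,z\in M$ there is a minimizing geodesic $\gamma$, with endpoints within $3\eta$ of $p$ and $z$, such that every ball $B(\gamma(t),\eta^C)$ carries a $(k,\eta)$-chart of width at most $C\eta'^{1/(n+1)}$.
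\end{proposition}

\begin{proof}
Let $P$ be an $\eta$-separated set of largest cardinality. Let $s,\alpha$ be high powers of $\eta$, fixed below. Let $\mathcal G$ be the set of points that, for each $q\in P$, have the form $\gamma_q(1-s)$ for some minimizing geodesic $\gamma_q:[0,1]\to M$ starting at $q$. Volume comparison gives $\mu(M\setminus\mathcal G)\le Cs\eta^{-n}$.

Fix $z_0\in\mathcal G$, and for each $q\in P$ choose a shortest vector in $\exp_{z_0}^{-1}(q)$. By Toponogov's theorem these vectors are $c\eta$-separated. At most $C\eta^{1-k}$ of them lie within $\eta$ of a given $(k-1)$-dimensional subspace, and we take $C_*$ larger than this $C$. So we can choose $k$ of them, each at distance more than $\eta$ from the span of the previous ones.

The corresponding geodesics extend beyond $z_0$ by at least $s\eta$. Lemma \ref{construct} applies with $\ell=s\eta$ and $a=(\eta/D)^k$. By Lemma \ref{width} and \eqref{almost}, if $r=c\alpha^4s\eta$ and $\eta'$ is below a sufficiently high power of $\eta$, then $B(z_0,r)$ is within Gromov-Hausdorff distance $C\alpha^{1/2}\eta^{-2k}r$ of a ball of radius $r$ in $\R^k$.

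By the segment inequality \cite{CC}, some minimizing geodesic from $B(p,\eta/2)$ to $B(z,\eta/2)$ has length at most $Cs\eta^{-2n}$ outside $\mathcal G$. If it is shorter than $\eta$, let $\gamma$ be a single point of $\mathcal G\cap B(p,\eta)$. Otherwise remove a piece of length $\eta/4$ at each end to get $\gamma$. By \eqref{CN}, we can choose $s,\alpha$ so that every $B(\gamma(t),r)$ is within $\eta^{20}r$ of the Euclidean ball.

Take points $p_i,q_i$ corresponding to the points $\pm r/2$ on the coordinate axes. By angle comparison, the directions to the $p_i$ are almost orthonormal. Now apply Lemmas \ref{construct} and \ref{width} at $\gamma(t)$.
\end{proof}

\section{A Carleman estimate with an adapted weight}\label{sec-carl}

This section is Euclidean. Let $2\le N\le n+1$ and $R\ge2$, and write $B_R\subset\R^N$ for the ball of radius $R$ about the origin. Constants depending also on $R$ are written $C_R,c_R$. Dilates of an ellipsoid $E$ are taken about its center, and $\|\cdot\|_E$ is the norm whose unit ball is a translate of $E$.

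Let $J$ and a symmetric matrix $a=(a^{ij})$ be smooth on $B_R$, and let $\Psi$ be smooth and convex on $\R^N$. We assume the following, with $C_0=C_0(n)$ and $\theta,\alpha_0>0$.
\begin{itemize}
\item[(A1)] $|J-1|+\|a-I\|\le\theta$ and $\Lip\Psi\le\theta$.
\item[(A2)] $|\p_ja^{ij}|\le C_0\Delta\Psi$ for each $i$.
\item[(A3)] Let $\alpha\ge\alpha_0$, and let $E$ be an ellipsoid with $20E\subset B_R$ and all semi-axes at least $C_0\alpha$. Suppose $\Psi$ is within $\alpha$ of an affine function on $20E$. Then there are linear coordinates, obtained from orthonormal ones by a matrix within $\theta$ of $I$, in which $E$ has semi-axes $\rho_1\le\dots\le\rho_N$ along the coordinate axes and
$$|a^{ij}/J-\delta^{ij}|\le C_0\big(\alpha/\rho_i+\alpha/\rho_j+\alpha^2/\rho_1^2\big)\quad\text{on }3E.$$
\end{itemize}
Put $P=-\p_ia^{ij}\p_j+\tau^2J$ and $\mathcal Du=\tau|u|+|\nabla u|$. All functions are real, and $\|\cdot\|$ is the $L^2$ norm.

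\begin{proposition}\label{carleman}
There is $\lambda_*=\lambda_*(n)$ with the following property. Let $\Omega\subset B_{R-1}$ be open, $0<\kappa<1$ and $\|\phi\|_{C^3(\R^N)}\le R$. Suppose that on $\overline\Omega$
\begin{equation}\label{adm}
\tfrac12\le|\nabla\phi|\le4,\qquad D^2\phi\ge-\kappa I,\qquad D^2\phi(\nabla\phi,\nabla\phi)\ge\lambda_*\kappa.
\end{equation}
Assume $\theta\le c_R\kappa$, $\tau\ge C_R\kappa^{-3}$ and $\alpha_0\le c/\tau$. Then there is a function $W$ with $|\nabla W-\tau\nabla\phi|\le C_R(\theta\tau+1)$ on $B_R$ such that
$$(\kappa/\tau)^{1/2}\|e^W\mathcal Du\|\le C\|e^W(\tau^{-1}|f|+|F|)\|$$
whenever $u\in C_c^\infty(\Omega)$ and $Pu=f+\div F$.
\end{proposition}

\subsection{A trace inequality}

Put $\varkappa=1/(3N+3)$. Integration by parts gives the next inequality with $\varkappa$ replaced by zero. The gain is needed to sum over frequencies.

\begin{lemma}\label{trace}
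Let $\psi$ be convex and $1$-Lipschitz on $\R^N$. Let $0<t_i\le1$, $\mathcal L=\sum t_i\p_i^2$ and $V=(t_i\p_i)_i$. Suppose $f\in H^\infty(\R^N)$, $\|f\|=1$, $\lambda\ge1$ and $e_0\in\R$ satisfy $\|Vf\|\le\lambda$ and $\|(\mathcal L+e_0)f\|\le\lambda$. Then $\int f^2\,\mathcal L\psi\le C\lambda^{1-\varkappa}$.
\end{lemma}

\begin{proof}
Let $\psi_r$ be the mollification of $\psi$ by a kernel supported in $B_r$ and positive on $\overline B_{r/2}$. Take $r=\lambda^{-2/3}$ and put $H=D^2\psi_{10r}\ge0$. The operator $A=2\nabla\psi_{10r}\cdot V+\mathcal L\psi_{10r}$ is antisymmetric, and the Morawetz identity gives
\begin{equation}\label{mor}
4\int H(Vf,Vf)=\int f^2\mathcal L^2\psi_{10r}-2\int Af\,(\mathcal L+e_0)f\le C\big(r^{-3}+\lambda(\lambda+r^{-1})\big)\le C\lambda^2.
\end{equation}

Fix a point $y_0$ and a unit vector $e$, and put $h=rH(y_0)(e,e)$. The function $q(y)=\psi(y+re)-\psi(y)$ is $2$-Lipschitz. Since $D^2\psi\ge0$,
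$$\int_{B(y_0,3r)}|\nabla q|\le r\Big(\int_{B(y_0,4r)}\Delta\psi\Big)^{1/2}\Big(\int_{B(y_0,4r)}\p_e^2\psi\Big)^{1/2}\le Cr^Nh^{1/2}.$$
By Poincar\'e's inequality and the Lipschitz bound, the oscillation of $q$ on $B(y_0,2r)$ is at most $Crh^{\beta}$, where $\beta=1/(2N+2)$. Convexity gives $q(y-re)\le r\p_e\psi(y)\le q(y)$. So $\p_e\psi$ oscillates by at most $Ch^\beta$ on $B(y_0,r)$. Consequently, almost everywhere,
$$|(\nabla\psi-\nabla\psi_r)\cdot Vf|\le C|Vf|^{1-2\beta}\big(rH(Vf,Vf)\big)^{\beta}.$$
By H\"older's inequality and \eqref{mor}, the right side has $L^2$ norm at most $C\lambda r^\beta$. Finally,
$$\int f^2\mathcal L\psi=\int f^2\mathcal L\psi_r-2\int f(\nabla\psi-\nabla\psi_r)\cdot Vf\le Cr^{-1}+C\lambda r^\beta\le C\lambda^{1-\varkappa}.\qedhere$$
\end{proof}

\subsection{The estimate on one ellipsoid}

Let $E$ be as in (A3), with $\alpha=\epsilon/\tau$, $\epsilon$ small and $\rho_1\ge1/\tau$. We work in the coordinates given by (A3). Let $|b|\le6\tau$ and $P_0=-\Delta+\tau^2$. The symbol of $e^{b\cdot y}P_0e^{-b\cdot y}$ is $p(\xi)=\zeta\cdot\zeta+\tau^2$, where $\zeta=\xi+ib$. Define
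$$\tilde p(\xi)=|p(\xi)|+\|\zeta\|_E+\rho_1^{-2},\qquad\|v\|_\pm^2=\int\tilde p^{\,\pm1}|\hat v|^2,$$
where $\|\zeta\|_E^2=\sum|\zeta_i|^2/\rho_i^2$.

In the \emph{normalized variables} $y_i/\rho_i$, with dual variables $\rho_i\xi_i$, the function $\tilde p$ is comparable to the sum of the absolute values of all derivatives of $p$. By Taylor's formula, translation by a vector of normalized length $L$ changes $\tilde p$ by a factor of at most $C(1+L)^2$. So a function supported in $3E$ acts by multiplication on each of the spaces with norms $\|v\|_\pm$ and $\|\tilde p(D)v\|$, with operator norm at most $C$ times its normalized $C^{N+3}$ norm. We also have
\begin{equation}\label{hor}
\|v\|_+\le C\|p(D)v\|_-\qquad(v\in C_c^\infty(2E)).
\end{equation}
Indeed, Malgrange's inequality \cite[Sections 7.3, 10.2]{H} bounds $\tilde p(\xi)|\hat v(\xi)|$ by $C$ times the mean of $|p\hat v|$ over the normalized complex unit ball about $\xi$. Each translation in this mean multiplies $p(D)v$ by an exponential, and the multiplier bound applies.

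\begin{lemma}\label{bilinear}
For $v,v'\in C_c^\infty(2E)$,
$$\big|\langle e^{b\cdot y}(P-P_0)e^{-b\cdot y}v,v'\rangle\big|\le C(\epsilon+\theta)\|v\|_+\|v'\|_+.$$
\end{lemma}

\begin{proof}
If $|\zeta|\ge20\tau$, then $\re p\ge|\zeta|^2/2$. Considering this region and its complement separately, we get $|\zeta|\le C(\tau+\tilde p^{1/2})$ and, from (A3),
\begin{equation}\label{symbol}
\sup_{3E}|a^{ij}/J-\delta^{ij}|\;|\zeta_i\zeta_j|\le C\epsilon\,\tilde p(\xi)\qquad\text{for all }i,j.
\end{equation}
Split $v=\sum v_M$ over dyadic $M$, where $\hat v_M$ is the restriction of $\hat v$ to $\{M/2<\tilde p\le M\}$. Only $M\ge\rho_1^{-2}$ occur. Take a cutoff $\chi$ supported in $3E$ and equal to one on $2E$. Then $v=\sum\chi v_M$, and likewise for $v'$.

Consider the term with $\chi v_M$ and $\chi v'_{M'}$. The operator $P-P_0$ is symmetric and $\tilde p$ is unchanged by $b\mapsto-b$, so we may assume $M\le M'$. Write
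$$P-P_0=(J-1)P_0-(a^{ij}-J\delta^{ij})\p_i\p_j-(\p_ja^{ij})\p_i.$$
By (A1) and \eqref{symbol}, the first two terms contribute at most $C(\epsilon+\theta)M\|v_M\|\|v'_{M'}\|$.

For the third term, let $\hat f$ be supported in $\{\tilde p\le M\}$. In normalized variables, $(\Psi-\text{affine})/\alpha$ is convex and $C$-Lipschitz on $3E$, and it extends to such a function on $\R^N$. Lemma \ref{trace}, with $t_i=\rho_1^2/\rho_i^2$ and $\lambda=\rho_1^2M$, gives
$$\int_{3E}f^2\Delta\Psi\le C\epsilon\tau^{-1}M(\rho_1^2M)^{-\varkappa}\|f\|^2.$$
If $M\ge\tau^2$, integration by parts also bounds this integral by $C\theta M^{1/2}\|f\|^2$. Apply these bounds to $v_M$, $(\p_i-b_i)v_M$ and $v'_{M'}$, using (A2) and $|\nabla\chi|\le C\tau$. The third term then contributes at most $\|v_M\|\|v'_{M'}\|$ times
$$C\epsilon(MM')^{1/2}(\rho_1^2M')^{-\varkappa/2}\quad\text{if }M\le\tau^2,\qquad C\theta M^{3/4}M'^{1/4}\quad\text{if }M>\tau^2.$$
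In all cases the total is at most $C(\epsilon+\theta)(M/M')^{\varkappa/2}\|v_M\|_+\|v'_{M'}\|_+$. Schur's test completes the proof.
\end{proof}

\subsection{The weight}

\begin{lemma}\label{weight}
For every $A\ge1$ there is a smooth function $\Phi$ on $\R^N$ with $D^2\Phi>0$ such that:
\begin{itemize}
\item[(i)] $|\nabla\Phi(y)-y|\le A\theta\tau$ and $D^2\Phi\le C(1+A\theta\tau)^2I$;
\item[(ii)] $|D^3\Phi(h,h,h)|\le CD^2\Phi(h,h)^{3/2}$;
\item[(iii)] $G=A\tau\Psi+|\cdot|^2/2$ is within $C$ of an affine function on each ellipsoid $\{y+h:D^2\Phi(y)(h,h)\le c\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi$ be the Legendre transform of $\xi\mapsto\log\int e^{\xi\cdot y-G(y)}dy$. Fix $y$, put $\xi=\nabla\Phi(y)$, and let $Y$ be a random vector with density proportional to $e^{\xi\cdot Y-G(Y)}$. Then $Y$ has mean $y$ and covariance $D^2\Phi(y)^{-1}$.

Integration by parts gives $\xi=\mathbb E\nabla G(Y)$ and $\operatorname{Cov}(e\cdot Y,\p_eG(Y))=1$ for unit vectors $e$. These two identities and the Cauchy-Schwarz inequality imply (i). Property (ii) says that $\mathbb E(e\cdot(Y-y))^3$ is bounded by $C\operatorname{Var}(e\cdot Y)^{3/2}$, which holds for log-concave laws. An isotropic log-concave density is within a factor $C$ of its value at the origin on the ball of radius $1/9$ \cite[Theorem 5.14]{LV}. This gives (iii).
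\end{proof}

\begin{proof}[Proof of Proposition \ref{carleman}]
We choose large constants $K$, $A$ and $\lambda_*$ in this order, all depending only on $n$. Put $W=\tau\phi+K\Phi$ and $r=(\kappa\tau)^{-1/2}$.

{\bf Step 1.} Suppose first that $u,f,F$ are supported in $B(y_*,r)$, where $y_*\in\overline\Omega$. Let $Q$ be the sum of $\kappa|y-y_*|^2$ and the second order Taylor polynomial of $\phi$ at $y_*$. Then $D^2Q\ge\kappa I$, and $W_*=K\Phi+\tau Q$ is within $2$ of $W$ on $B(y_*,r)$. Define
$$E_y=\{y+h:D^2W_*(y)(h,h)\le c_0^2K\},$$
with $c_0=c_0(n)$ small. The function $W_*/K$ also satisfies (ii). Integrating (ii) along segments shows that $D^2W_*$ stays within a factor $2$ of $D^2W_*(y)$ on $20E_y$.

So the ellipsoids $E_y$ define a slowly varying metric, and \cite[Theorem 1.4.10]{H} gives a partition of unity $\chi_j$ with the following properties. The function $\chi_j$ is supported in $\frac1{20}E_j$, where $E_j=E_{y_j}$. Its normalized derivatives are bounded. Each $2E_j$ meets the supports of at most $C$ functions $\chi_i$, and we write $i\sim j$ for these.

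We keep only the indices with $\chi_ju\ne0$. The ellipsoids $E_j$ have diameter at most $C\sqrt Kr$. By Lemma \ref{weight}, the setting of Lemma \ref{bilinear} holds on each of them, with $\epsilon=C/A$ and $b=b_j=\nabla W_*(y_j)$. Let $p_j$, $\tilde p_j$ and $\|\cdot\|_{\pm,j}$ be the associated symbols and norms.

We have $b_j/\tau=\nabla\phi(y_*)+O(C_R(\theta+r))$, and the coordinates of (A3) are within $\theta$ of orthonormal ones. By \eqref{adm}, $\tilde p_j\ge c(\lambda_*\kappa\tau^3/K)^{1/2}$. Together with the bound on $\re p_j$ for large $\xi$, this gives
\begin{equation}\label{gain}
\tilde p_j(\xi)\ge c\Lambda(\tau^2+|\xi|^2),\qquad\Lambda=\big(\lambda_*\kappa/(K\tau)\big)^{1/2}.
\end{equation}

If $i\sim j$, then $\tilde p_j\le CK^2\tilde p_i$. To see this, replace the quadratic form in both $p_i$ and $p_j$ by $(a/J)(y_i)$. By \eqref{symbol}, this changes $\tilde p_i$ and $\tilde p_j$ by bounded factors. The two new polynomials differ by the translation $b_j-b_i$ in the imaginary direction, whose normalized length is at most $CK$.

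Let $\ell_j$ be the tangent affine function of $W_*$ at $y_j$, and put $n_j=\|\chi_je^{\ell_j}u\|_{+,j}$. Fix $j$ and let $v=e^{\ell_j}u$. Choose cutoffs with bounded normalized derivatives as follows:
\begin{itemize}
\item $\chi$ is supported in $E_j$ and equals one on $\frac12E_j$;
\item $\tilde\chi$ is supported in $2E_j$ and equals one on $E_j$;
\item $\chi'$ is supported in $2E_j\setminus\frac25E_j$ and equals one on $E_j\setminus\frac12E_j$.
\end{itemize}
Then
$$p_j(D)\chi v=[p_j(D),\chi]\chi'v-\chi e^{\ell_j}(P-P_0)e^{-\ell_j}\tilde\chi v+\chi e^{\ell_j}Pu.$$
From \eqref{hor}, Lemma \ref{bilinear}, \eqref{gain} and $\ell_j\le W_*$ we obtain
$$n_j\le C\|\chi'v\|_{+,j}+C(\epsilon+\theta)\|\tilde\chi v\|_{+,j}+C\Lambda^{-1/2}\|e^{W_*}(\tau^{-1}|f|+|F|)\|_{L^2(E_j)}.$$

In the first two norms write $v=\sum_ie^{\ell_j-\ell_i}\chi_ie^{\ell_i}u$. On $\operatorname{supp}\chi'$ we have $W_*-\ell_j\ge c_0^2K/25$, and on $\frac1{10}E_i$ we have $W_*-\ell_i\le c_0^2K/100$. So $\ell_j-\ell_i\le-cK$ on the intersection of these sets. The multiplier bound shows that the first two terms are at most
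$$\big(CK^Ce^{-cK}+Ce^{CK}(\epsilon+\theta)\big)\sum_{i\sim j}n_i.$$
We make this coefficient small by choosing $K$, then $A$, then the bound on $\theta$. Square, sum over $j$ and absorb. By \eqref{gain}, $\sum n_j^2\ge ce^{-CK}\Lambda\|e^{W_*}\mathcal Du\|^2$. Since $K$ is now fixed,
\begin{equation}\label{local}
(\lambda_*\kappa/\tau)^{1/2}\|e^W\mathcal Du\|\le C\|e^W(\tau^{-1}|f|+|F|)\|,
\end{equation}
with $C$ independent of $\lambda_*$.

{\bf Step 2.} For general $u$, take a partition of unity by functions $\chi$ supported in balls of radius $r$, with bounded overlap and $|\nabla\chi|\le C/r$. We have
\begin{equation}\label{cut}
P(\chi u)=\chi f-F\cdot\nabla\chi-a\nabla\chi\cdot\nabla u+\div(\chi F-ua\nabla\chi).
\end{equation}
Apply \eqref{local} to each $\chi u$ and sum the squares. The terms containing $u$ add $C(\tau r)^{-1}\|e^W\mathcal Du\|$ to the right side. Since $(\tau r)^{-1}=(\kappa/\tau)^{1/2}$, they are absorbed when $\lambda_*$ is large.
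\end{proof}

\section{Averaging over the fibers}\label{sec-avg}

Let $Z$ be a complete manifold of dimension $n+1$ with $\sec\ge-1$. Assume that a ball of radius $100R$ in $Z$ carries an $(N,\theta)$-chart of width at most $w$. We say that a point $z$ of this ball lies \emph{over} a set if $x(z)$ belongs to that set.

\begin{proposition}\label{maxp}
Let $\Omega,\phi,\kappa$ be as in Proposition \ref{carleman}. Suppose $\theta\le c_R\kappa$, $\tau\ge C_R\kappa^{-3}$ and $w\le\tau^{-C}$. If $\Delta U=\tau^2U$ over the $1$-neighborhood of $\Omega$, then
$$\sup_{x\in\Omega}e^{\tau\phi(x)}|U|\le\tau^Ce^{C_R\theta\tau}\sup_{\operatorname{dist}(x,\p\Omega)\le10/\tau}e^{\tau\phi(x)}|U|.$$
\end{proposition}

We may assume $\theta\ge1/\tau$ and $w>0$. Put $\sigma=w^{1/(N+4)}$ and $\alpha_0=\sqrt\sigma$. By Lemma \ref{density}, we can normalize the volume measure $\mu$ of $Z$ so that $x_\#\mu$ has density $1+O(\theta)$ on $B_{2R}$. Let $\chi_\sigma$ be a standard mollifier, and set
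$$\mathcal Ah(y)=\int\chi_\sigma(y-x(z))h(z)\,d\mu(z),\qquad J=\mathcal A1,\qquad a^{ij}=\mathcal Ag^{ij}.$$
For every vector field $Y$, integration by parts gives
\begin{equation}\label{div}
\mathcal A(\div Y)=\p_i\mathcal A\langle Y,\nabla x_i\rangle.
\end{equation}

\begin{lemma}\label{model}
There is a smooth convex function $\Psi_0$ on $\R^N$ such that $J,a,\Psi_0$ satisfy {\rm(A1)--(A3)}, with $\theta$ replaced by $C_R\theta$ and with $C_0$ depending only on $n$.
\end{lemma}

\begin{proof}
Call a geodesic \emph{almost horizontal} if $|dx(\gamma')|\ge|\gamma'|/2$ along it. By \eqref{straight} and \eqref{almost}, this includes geodesics that start horizontally and minimizing geodesics of length at least $10w$. Put $\Psi_1=2\Psi+C\theta|x|^2$. It follows from \eqref{chart} that
\begin{equation}\label{dom}
|\Delta(\xi\cdot x)|\le\Delta\Psi_1\quad(|\xi|\le1),\qquad|(x\circ\gamma)''|\le(\Psi_1\circ\gamma)''\quad\text{for almost horizontal }\gamma.
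\end{equation}

{\bf Step 1: the function $\Psi_0$.} For $z$ over $B_{2R}$, let $\ell_z$ be the affine function such that $\Psi_1-\ell_z\circ x$ and its horizontal derivatives vanish at $z$. Its slope is at most $C_R\theta$. By \eqref{dom}, $\Psi_1\ge\ell_z\circ x$ along the geodesics $\exp_z(tZ_h)$. By \eqref{straight} and Brouwer's theorem, these geodesics meet every fiber over $B_{2R}$. So $\Psi_1\ge\ell_z\circ x-w$ over $B_{2R}$.

Let $\bar\Psi$ be the mollification of $\sup_z\ell_z$ at scale $w$. It is convex and $C_R\theta$-Lipschitz, and $|\Psi_1-\bar\Psi\circ x|\le2w$ over $B_{2R}$. Put
$$\Psi_0=\bar\Psi*\chi_\sigma+\sigma(1+|y|^2)^{1/2}.$$
Then (A1) holds, and $|\Psi_1-\Psi_0\circ x|\le\alpha_0$ over $B_{2R}$.

The chain rule and \eqref{dom} give $\Delta(\bar\Psi\circ x)\le2(\Delta\bar\Psi)\circ x+\frac12\Delta\Psi_1$. Also $\Delta\Psi_1$ has integral at most $C_R$ over $B_{2R}$, so $\Delta[\chi_\sigma(y-x)]$ has $L^1$ norm at most $C_R\sigma^{-N-2}$. Therefore
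$$\mathcal A(\Delta\Psi_1)\le\mathcal A\Delta(\bar\Psi\circ x)+C_Rw\sigma^{-N-2}\le C\Delta\Psi_0+\tfrac12\mathcal A(\Delta\Psi_1).$$
By \eqref{div}, $\p_ja^{ij}=\mathcal A(\Delta x_i)$. This proves (A2).

{\bf Step 2: geodesics over an ellipsoid.} Let $E$ and $\alpha$ be as in (A3), let $\ell$ be the affine function, and take $C_0$ large. Then $|\nabla\ell|\le1/2$. The function $\psi=\Psi_1-\ell\circ x$ satisfies $|\psi|\le2\alpha$ over $20E$, and $|(x\circ\gamma)''|\le2(\psi\circ\gamma)''$ along almost horizontal geodesics.

Let $\gamma$ be almost horizontal, with $\gamma(0)$ over $5E$ and with $h=dx(\gamma'(0))$ satisfying $\|h\|_E\le11$. We claim that
\begin{equation}\label{line}
|x(\gamma(t))-x(\gamma(0))-th|\le C\alpha\qquad(|t|\le1).
\end{equation}
Suppose $\gamma$ stays over $20E$ on $[-t_1,t_1]$, where $t_1\le1$. Convexity gives $|(\psi\circ\gamma)'(0)|\le C\alpha/t_1$, and integrating twice yields \eqref{line} on this interval. Hence $\gamma$ stays over $17E$ there, and by continuity we can take $t_1=1$.

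Next, let $z,z'$ lie over $5E$, and let $\gamma(t)=\exp_z(te)$, $0\le t\le1$, be minimizing from $z$ to $z'$. We claim that
\begin{equation}\label{chord}
dx(e)=x(z')-x(z)+O(\alpha).
\end{equation}
This is trivial if $|e|\le10w$. Otherwise put $y_t=(1-t)x(z)+tx(z')$. By \eqref{dom},
$$|x(\gamma(t))-y_t|\le(1-t)\Psi_1(z)+t\Psi_1(z')-\Psi_1(\gamma(t))\le C\alpha+\tfrac12|x(\gamma(t))-y_t|.$$
So $x\circ\gamma$ stays within $C\alpha$ of the chord, whose $E$-length is at most $10$. If $\|dx(e)\|_E>11$, this contradicts \eqref{line} applied to an initial arc of $\gamma$. Hence \eqref{line} applies to $\gamma$ and gives \eqref{chord}.

{\bf Step 3: proof of {\rm(A3)}.} Fix $h$ with $\|h\|_E\le1$. For $z$ over $4E$, let $z_s$, $0\le s\le1$, be the integral curve of $Z_h$ from $z$. By \eqref{chord}, $d(z,z_1)\ge|Z_h(z)|-C\alpha$. By \eqref{line} for the geodesic $\exp_z(tZ_h)$ and by \eqref{almost}, $d(z,z_1)\le|Z_h(z)|+C\alpha$. Both lengths are at most $2|h|$, so
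\begin{equation}\label{length}
d(z,z_1)^2=g_z(h,h)+O(\alpha|h|).
\end{equation}
Write $\mathsf d=d^2/2$. For $z''$ over $5E$, the first variation formula and \eqref{chord} give, for almost every $s$,
$$\frac{d}{ds}\mathsf d(z_s,z'')=g_{z_s}\big(x(z_s)-x(z''),h\big)+O(\alpha|h|).$$
Let $z'$ lie over $4E$. Use this with $z''=z'$ and with $z''=z'_1$, subtract and integrate:
$$\square(z,z'):=\mathsf d(z_1,z')-\mathsf d(z,z')-\mathsf d(z_1,z'_1)+\mathsf d(z,z'_1)=\int_0^1g_{z_s}(h,h)\,ds+O(\alpha|h|).$$
The integral does not depend on $z'$, while $\square$ is symmetric in its two arguments. Hence $\square(z,z)=\square(z',z')+O(\alpha|h|)$. Since $\square(z,z)=d(z,z_1)^2$, \eqref{length} gives
$$|g_z(h,h)-g_{z'}(h,h)|\le C\alpha|h|.$$

Fix $z'$, and choose $g_{z'}$-orthonormal coordinates along the principal axes of $E$. Polarization with $h=(\rho_ie_i\pm\rho_je_j)/2$ shows that the entries of $g_z-I$ are at most $C(\alpha/\rho_i+\alpha/\rho_j)$. Inverting the matrix adds an error $C\alpha^2/\rho_1^2$. On $3E$, the matrix $a/J$ is an average of the matrices $g_z^{-1}$ with $z$ over $4E$. This proves (A3).
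\end{proof}

\begin{proof}[Proof of Proposition \ref{maxp}]
Let $W$ be the weight given by Proposition \ref{carleman} and Lemma \ref{model}. Let $S$ and $S_\p$ be the two suprema in the statement, with $e^W$ in place of $e^{\tau\phi}$. It suffices to prove $S\le\tau^CS_\p$.

The gradient estimate \cite{CY}, applied to the harmonic function $U\cos(\tau t)$ on $Z\times\R$, gives $|\nabla U(z)|\le C\tau\sup_{B(z,1/\tau)}|U|$. For $y\in\Omega$, let $L(y)$ be the supremum of $|\nabla U|$ over $B(y,5\sigma)$. Then $e^WL\le C\tau(S+S_\p)$ on $\Omega$, and $e^WL\le C\tau S_\p$ within $2/\tau$ of $\p\Omega$.

Put $u=\mathcal AU/J$ and $V^i=\mathcal A\langle\nabla U,\nabla x_i\rangle$. Then $|U-u(y)|\le C\sigma L(y)$ over $B(y,\sigma)$, and $|\nabla u|\le CL$. By \eqref{div}, $\div V=\tau^2Ju$. So $Pu=\div F$, where $F=V-a\nabla u$.

To estimate $F$ at $y$, apply \eqref{div} to $(U-u_0)\nabla x_i$, where $u_0$ is the constant $u(y)$:
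$$\p_j\mathcal A\big((U-u_0)g^{ij}\big)=V^i+\mathcal A\big((U-u_0)\Delta x_i\big).$$
If $g^{ij}$ is replaced by the constant $(a^{ij}/J)(y)$, the left side at $y$ becomes $a^{ij}\p_ju$. By \eqref{chart}, $|\nabla g^{ij}|+|\Delta x_i|\le C(\Delta\Psi_1+1)$. The $L^1$ Poincar\'e inequality on balls of radius $2\sigma$ in $Z$ therefore gives
$$|F(y)|\le CL(y)\omega(y),\qquad\omega(y)=\sigma^{1-N}\int_{x^{-1}(B(y,5\sigma))}(\Delta\Psi_1+1)\,d\mu.$$
Integration by parts against a cutoff shows that $\omega\le C_R$, and Fubini's theorem gives $\int_\Omega\omega\le C_R\sigma$. Hence $\|e^WF\|_{L^2(\Omega)}\le C_R\tau\sigma^{1/2}(S+S_\p)$.

Take $\chi\in C_c^\infty(\Omega)$ equal to one at distance at least $2/\tau$ from $\p\Omega$, with $|\nabla\chi|\le C\tau$. Proposition \ref{carleman} and \eqref{cut} yield
$$\|e^W\chi u\|\le\tau^C\big(\sigma^{1/2}S+S_\p\big).$$
If $S>S_\p$, then $S$ is attained at a point $z$ over $\Omega$ with $\operatorname{dist}(x(z),\p\Omega)>10/\tau$. The gradient estimate gives $|u|\ge|U(z)|/2$ on $B(x(z),c/\tau)$. So the left side is at least $c\tau^{-N/2}S$. The term with $\sigma^{1/2}$ is absorbed because $w\le\tau^{-C}$.
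\end{proof}

\section{Quantitative unique continuation}\label{sec-uc}

\subsection{Crossing a non-characteristic plane}

For $s>0$, put $S(t)=\sqrt{s^2+t^2}$ and $k_s(t)=\tau sK_1(\tau S)/(\pi S)$, where $K_1$ is the modified Bessel function. This is the Poisson kernel of $\p_s^2+\p_t^2-\tau^2$ in a half-plane. It is positive, and its Fourier transform is $e^{-s\sqrt{\tau^2+\omega^2}}$. So $e^{\tau s}k_s$ is an even probability density with variance $s/\tau$. For $s,\tau\ge1$ and $|\operatorname{Im}t|\le s/2$, it is holomorphic in $t$ and
\begin{equation}\label{kernel}
|k_s(t)|\le C\tau e^{-\tau\re S(t)}.
\end{equation}

Let $u$ solve the wave equation on $M\times\R$, with $|u|\le1$, and define
$$U(z,s;t_0)=\int k_s(t_0-t)u(z,t)\,dt.$$
For fixed $t_0$, this function solves $(\Delta+\p_s^2)U=\tau^2U$, and $|U|\le e^{-\tau s}$. If $|u(z,t)|\le e^{-\nu}$ for $|t-t_0|\le T$, then for $s,T$ in a bounded range with $s\ge1$,
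\begin{equation}\label{Ubound}
|U(z,s;t_0)|\le e^{-\nu}+C\tau e^{-\tau\sqrt{s^2+T^2}}.
\end{equation}

We fix constants depending only on $n$. Let $\beta>0$ be small compared with $1/\lambda_*$. Put $s_1=10^4+2\beta^{-1/2}$ and $q_0=1/(16\sqrt{s_1})$. Let $R\ge10s_1$ be large enough to bound the $C^3$ norms of the two weights below, extended from a neighborhood of $\overline\Omega$. From now on constants may depend on $R$. Set
$$\mathcal M_\tau u(z,t)=e^{\tau s_1}U(z,s_1;t).$$
This is again a wave, and it is bounded by one.

\begin{lemma}\label{step}
Let $\e\le c$, $\nu\ge\e^{-20}$, $\tau=\nu/(10R)$ and $|q|\le1-\e$. Let $M$ be a closed $n$-manifold with $\sec\ge-1$. Suppose $B(z_0,100R)\subset M$ carries a $(k,\e^3)$-chart of width at most $\nu^{-C}$. If $u$ is a wave with $|u|\le1$ and
$$|u|\le e^{-\nu}\quad\text{where}\quad|x|\le R,\quad|t|\le R,\quad x_k+qt\le-\e^3,$$
then $|\mathcal M_\tau u(z_0,0)|\le e^{-\e^5\nu}$.
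\end{lemma}

\begin{proof}
The map $y=(x,s-s_1)$ is a $(k+1,\e^3)$-chart on $M\times\R$ of the same width. We apply Proposition \ref{maxp} to $U$. The term $e^{-\nu}$ in \eqref{Ubound} is negligible throughout, because $\nu\ge100s_1\tau$. Reversing time if necessary, we assume $q\ge0$.

{\bf Case 1: $q\le q_0$.} Take $t_0=0$. Write $x=(x',x_k)$, and put
$$\varrho'=\beta\big(|x'|^2+(s-s_1)^2\big),\qquad\varrho=\tfrac18-x_k-\varrho',\qquad\phi=s+\varrho+\varrho^2.$$
Let $\Omega=\{-\frac14<\varrho<1,\ \varrho'<1\}$. There $\nabla\varrho=-e_k+O(\sqrt\beta)$, $D^2\phi\ge-6\beta I$ and $D^2\phi(\nabla\phi,\nabla\phi)\ge\frac14$. So \eqref{adm} holds with $\kappa=6\beta$.

Near the face $\varrho=-\frac14$ we have $\phi\le s$. Near the other faces we have $x_k\le-\frac12$, so \eqref{Ubound} applies with $T=4\sqrt{s_1}$, and $\sqrt{s^2+T^2}\ge s+3\ge\phi$. Hence $e^{\tau\phi}|U|\le C\tau$ near $\p\Omega$. At $y=0$ we have $\phi\ge s_1+\frac18$. Proposition \ref{maxp} gives $|\mathcal M_\tau u(z_0,0)|\le e^{-\tau/10}$, which suffices.

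{\bf Case 2: $q_0\le q\le1-\e$.} Let $t_0\in[-2,-1]$, $\rho=q_0/10$ and $\Omega=\{|y|<\rho\}$. Put
$$\psi=-(\e^3+x_k)/q-t_0,\qquad H=\sqrt{s^2+\psi^2}.$$
Near $\overline\Omega$ we have $\frac12\le\psi\le3$, and \eqref{Ubound} gives $|U|\le C\tau e^{-\tau H}$. The function $H$ is convex, $1\le|\nabla H|^2\le2$, and
$$D^2H(\nabla H,\nabla H)=(q^{-2}-1)^2s^2\psi^2H^{-5}\ge c\e^2.$$
So for $b=c_1\e^2$ with $c_1$ small, $\phi=H+b(1-|y|^2/\rho^2)$ satisfies \eqref{adm} with $\kappa=2b/\rho^2$. It equals $H$ on $\p\Omega$. Proposition \ref{maxp} gives
\begin{equation}\label{improved}
|U(z_0,s_1;t_0)|\le e^{-\tau(H|_{y=0}+b/2)}\qquad(-2\le t_0\le-1).
\end{equation}

We transfer this gain to $t_0=0$. Let $T_0=-\e^3/q$, take $s=s_1$ in $S$, and consider the subharmonic function
$$h(\zeta)=\tau^{-1}\log|U(z_0,s_1;T_0+\zeta)|+\re S(\zeta)-C\tau^{-1}\log\tau,\qquad|\zeta|<3.$$
We know that $|u(z_0,t)|\le e^{-\nu}$ for $-R\le t\le T_0$. The function $\re S(\zeta)$ is even in $\re\zeta$ and increases with $|\re\zeta|$. So \eqref{kernel} implies $h(\zeta)\le C(\re\zeta)_+^2$. By \eqref{improved}, $h\le-b/2$ on $[-1.9,-1.1]$.

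Comparison with the harmonic measure of this segment in the left half-disc gives $h\le-cb|\re\zeta|$ for $\re\zeta\le0$ and $|\zeta|\le1$. Poisson's inequality on the circle $|\zeta|=r<1$ then gives $h\le-cbr+Cr^2$ for $|\zeta|\le r/2$. Take $r$ to be a small multiple of $b$. Since $|T_0|\le C\e^3$, we get $h(-T_0)\le-cb^2$. Thus $|\mathcal M_\tau u(z_0,0)|\le\tau^Ce^{-c\e^4\tau}\le e^{-\e^5\nu}$.
\end{proof}

\subsection{Propagation along a geodesic}

\begin{proposition}\label{sweep}
There is $C_1=C_1(n,D)$ with the following property. Let $\e\le c$, $\eta\le\e^8$ and $T\le D$. Suppose $M\in\MM(n,D)$ is $k$-thick at scale $\eta$ and not $(k+1)$-thick at scale $\exp(-\eta^{-C_1})$. Let $u$ be a wave with $|u|,|\nabla u|,|\p_tu|\le1$, and suppose that
$$|u|\le1/\exp_2(\eta^{-C_1})\quad\text{on }B(p,\e)\times[-T,T].$$
Then $|u(z,0)|\le C\e$ whenever $d(p,z)\le T$.
\end{proposition}

\begin{proof}
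By the Lipschitz bound, we may assume $d(p,z)\le T-C\e$. Let $\gamma:[0,l]\to M$ be the unit speed geodesic from Proposition \ref{geodesic}, and let $r_1=\eta^C$ be the radius of its charts. Put $\rho=r_1^2/(100D)$ and $r=\e^4\rho$, and define
$$\Gamma(z,t)=\sqrt{t^2+\e^2}+\min_{0\le l'\le l}\Big(\frac{l'}{1-\e}+\frac{d(z,\gamma(l'))^2}{2\rho}\Big).$$
Then $\Gamma(\gamma(l),0)\le T-2\e$. Let
$$L=\lfloor2(T-\e)/(\e^3r)\rfloor,\qquad\nu_j=\e^{-20-10(L-j)}\quad(0\le j\le L).$$
We have $\nu_0\le\exp(\eta^{-C})$. So we can choose $C_1$ such that the assumed bound on $u$ is at most $e^{-\nu_0}$ and the charts have width at most $r\nu_0^{-C}$.

Put $u_0=u$ and $u_{j+1}=\mathcal M_{\tau_j}u_j$, where $\tau_j=\nu_j/(10R)$ and $\mathcal M$ is formed after dividing distance and time by $r$. We prove by induction that $|u_j|\le e^{-\nu_j}$ on
$$\{\Gamma\le j\e^3r/2\}\ \cup\ \big(B(p,\e)\times\{|t|\le T-j\e/L\}\big).$$
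For $j=0$ the first set is empty, and the claim is the hypothesis.

Assume the claim for $j$. Since $\e/(Lr)\ge c\e^4$, \eqref{kernel} shows that the averaging kernel has mass at most $C\tau_je^{-c\e^8\tau_j}$ outside $|t|\le\e/L$. This gives the claim for $j+1$ on the cylinder.

Now let $\Gamma(z_0,t_0)\le(j+1)\e^3r/2$. Let $a=\gamma(l')$ realize the minimum in $\Gamma$, and put $d_0=d(z_0,a)$ and $\pi_0=d_0/\rho$. Then $d_0\le r_1/5$, so $B(z_0,r_1/2)$ carries a chart. If $\pi_0<1/(1-\e)$, minimality forces $l'=0$, and $(z_0,t_0)$ lies in the cylinder just treated.

Suppose $\pi_0\ge1/(1-\e)$. Let $a'$ be the point at distance $\rho=\e^{-4}r$ from $z_0$ on a minimizing geodesic to $a$. Rotate the chart so that $x(a')$ lies on the negative $x_k$-axis. For $|x(z')|\le Rr$, \eqref{almost} gives
$$d(z',a)\le d(z',a')+d_0-\rho\le d_0+x_k(z')+C\e^4r.$$
Put $q=t_0/(\pi_0\sqrt{t_0^2+\e^2})$, so that $|q|\le1-\e$. For $|t'|\le Rr$ it follows that
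$$\Gamma(z',t_0+t')\le\Gamma(z_0,t_0)+\pi_0\big(x_k(z')+qt'+C\e^4r\big).$$
Where $x_k+qt'\le-\e^3r$, the right side is at most $j\e^3r/2$, and so $|u_j|\le e^{-\nu_j}$ there. Lemma \ref{step}, after rescaling, gives $|u_{j+1}(z_0,t_0)|\le e^{-\nu_{j+1}}$. This completes the induction.

In particular, $|u_L(\gamma(l),0)|\le e^{-\nu_L}\le\e$. The wave $u_L$ is the convolution of $u$ in time with an even probability density of variance $\sum_js_1r^2/\tau_j\le\e^2$. So $|u_L-u|\le\e$. Since $d(\gamma(l),z)\le3\eta$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uc}]
We may assume $T\le D$. By \eqref{eig}, the function $u$ and its Lipschitz constants in space and time are bounded by $C$.

Let $X=M$ be a manifold, and put $\eta_0=\e^8$. Under \eqref{Vm}, $M$ is $(n-m)$-thick at scale $\eta_0$ when $\e$ is small in terms of $v$. In general, either $\operatorname{diam}M\le\e$ and the conclusion is immediate, or $M$ is $1$-thick at scale $\eta_0$. In the latter case we put $m=n-1$.

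Define $\eta_{i+1}=\exp(-\eta_i^{-C_1})$. Let $i\ge0$ be the least index such that $M$ is not $(n-m+i+1)$-thick at scale $\eta_{i+1}$. Then $i\le m$, and Proposition \ref{sweep} applies to a constant multiple of $u$, with $k=n-m+i$ and $\eta=\eta_i$. Since $\exp_2(\eta_m^{-C_1})\le\exp_{m+2}(\e^{-C})$, this proves the theorem for manifolds.

For a limit space $X$, take manifolds $M_i\to X$. Approximate $f$ by a finite sum of eigenfunctions, and approximate that sum by eigenfunctions of $M_i$. The corresponding waves converge uniformly on bounded time intervals. The argument above used \eqref{Vm} only for thickness at the single scale $\eta_0$, and this passes to $M_i$ for large $i$. Apply the manifold case with $\e/2$ in place of $\e$ and pass to the limit.
\end{proof}

\section{Reconstruction of the metric and the measure}\label{sec-rec}

In this section constants may depend on $r_0$. We put $m=n-1$ when \eqref{Vm} is not assumed. With $C$ as in Theorem \ref{uc}, define $\e$ by $\exp_{m+2}(\e^{-C})=\delta^{-1/2}$. Put $t=\e^{1/K}$, where $K$ is a large constant chosen below. We show that $d_{mGH}(X,X')\le Ct^c$, which proves Theorem \ref{main}.

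Write $z\sim z'$ if $z\in X$ and $z'\in X'$ satisfy
$$|d(x_l,z)-d'(x'_l,z')|\le5t\quad\text{for all }l.$$
Fix an even real Schwartz function $\chi$ with $\chi(0)=1$, $|\chi|\le1$ and $\hat\chi\in C_c^\infty(-1,1)$. Define
$$G(z,z')=\sum_{j\le1/\delta}\chi(t\sqrt{\lambda_j})\phi_j(z)\phi'_j(z').$$

\begin{lemma}\label{support}
If $K$ is large, then $|G(z,z')|\le t$ unless $z\sim z'$.
\end{lemma}

\begin{proof}
Consider the kernel of $\chi(t\sqrt{-\Delta})\cos(s\sqrt{-\Delta})$ for $|s|\le D$. By \eqref{eig}, truncating its eigenfunction expansion at $j=1/\delta$ causes an error $O(t^{-C}\delta)$. So does exchanging primed and unprimed data in the truncated sum. By finite speed, the kernel vanishes at pairs of points at distance greater than $t+|s|$.

We first show that $d'(x'_l,x'_{l'})\le3\e$ implies $d(x_l,x_{l'})\le2t$. Let $f_z$ be the kernel of $\chi(t\sqrt{-\Delta})$ with one variable fixed at $z$. It has integral one, so $\|f_z\|\ge1$. If $d(x_l,x_{l'})>2t$, then $f_{x_l}$ and $f_{x_{l'}}$ have disjoint supports, and $\|f_{x_l}-f_{x_{l'}}\|\ge1$. Computing this norm from the primed data bounds its square by $t^{-C}(\e+\delta)<1$, a contradiction.

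Fix $z$ and $l$. Choose a ball $B(p_1,\e)\subset B(p',r_0)\cap B(x'_l,2\e)$ in $X'$. Each of its points is within $\delta$ of some $x'_{l'}$, and then $d(x_l,x_{l'})\le2t$. Hence the wave $\cos(s\sqrt{-\Delta'})G(z,\cdot)$ is $O(t^{-C}\delta)$ on this ball for $|s|<d(x_l,z)-3t$. Also $\|(1-\Delta')^{n+1}G(z,\cdot)\|\le t^{-C}$. Theorem \ref{uc} gives
$$|G(z,z')|\le t^{-C}\e\quad\text{if }d'(x'_l,z')\le d(x_l,z)-5t.$$
The same argument with $X$ and $X'$ exchanged gives the other inequality.
\end{proof}

Since $G$ has integral one in each variable, every point of either space is related to some point of the other. The relation is closed, so we can choose Borel maps $F:X'\to X$ and $F':X\to X'$ with $F(z')\sim z'$ and $z\sim F'(z)$.

\begin{lemma}\label{holder}
If $z_1\sim z'_1$ and $z_2\sim z'_2$, then $d(z_1,z_2)\le C(d'(z'_1,z'_2)+t)^{1/2}$.
\end{lemma}

\begin{proof}
This is a comparison argument as in \cite[Section 5]{FILLN}. Put $\alpha=d'(z'_1,z'_2)+11t$. The functions $d(\cdot,z_1)$ and $d(\cdot,z_2)$ differ by at most $\alpha$ on the closed ball of radius $r_0$ about $p$. If $z_1$ lies in this ball, we are done.

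Otherwise let $y$ be the point at distance $r_0$ from $p$ on a minimizing geodesic to $z_1$. We may assume $y\neq z_2$. Then $d(p,z_2)\ge d(p,y)+d(y,z_2)-2\alpha$. Angle comparison gives $\angle z_1yz_2\le C(\alpha/d(y,z_2))^{1/2}$. Since $|d(y,z_1)-d(y,z_2)|\le\alpha$, hinge comparison yields $d(z_1,z_2)\le C\alpha^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal T:L^2(X)\to L^2(X')$ have kernel $G$. Then $\|\mathcal T\|\le1$, $\mathcal T1=1$, and $\mathcal T$ preserves integrals. Let $\mathcal T_0$ have as kernel the restriction of $G$ to related pairs. By Lemma \ref{support}, $\|\mathcal T-\mathcal T_0\|\le t$.

Let $\psi$ be a function on $X$ with $\|\psi\|_\infty+\Lip\psi\le C$. By Lemma \ref{holder}, $|\psi(z)-\psi(Fz')|\le\alpha:=C\sqrt t$ whenever $z\sim z'$. Decompose $X$ and $X'$ according to which interval $[i\alpha,(i+1)\alpha)$ contains the value of $\psi$, respectively $\psi\circ F$. The operator $\mathcal T_0$ is block tridiagonal for these decompositions. Hence the operator $(\psi\circ F)\mathcal T_0-\mathcal T_0\psi$ has norm at most $C\alpha$. Applying it to the constant function gives
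\begin{equation}\label{intertwine}
\|\psi\circ F-\mathcal T\psi\|_{L^2}\le C\sqrt t.
\end{equation}
In particular $|\int\psi\circ F\,d\mu'-\int\psi\,d\mu|\le C\sqrt t$. So $F_\#\mu'$ is within Prokhorov distance $Ct^{1/4}$ of $\mu$.

It remains to bound the distortion. Put $\varrho=t^{1/(n+1)}$ and $s=\varrho^{1/4}$. We have $\|P'_s\mathcal T-\mathcal TP_s\|\le\delta$. By \eqref{intertwine} for $\psi$ and for $P_s\psi$, the function $P'_s(\psi\circ F)-(P_s\psi)\circ F$ has $L^2$ norm at most $C\sqrt t$. By \eqref{BL} and Lemma \ref{holder}, it oscillates by at most $C\sqrt\varrho$ on balls of radius $\varrho$. These balls have measure at least $c\varrho^n$. Therefore
\begin{equation}\label{heat}
\|P'_s(\psi\circ F)-(P_s\psi)\circ F\|_\infty\le C\sqrt\varrho=Cs^2.
\end{equation}

Fix $z'_1\in X'$, and put $\psi=d(Fz'_1,\cdot)$ and $h=\psi\circ F$. Apply \eqref{heat} to $\psi$ and $\psi^2$, and use \eqref{BL} on both spaces:
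$$2s(1-Cs)(\Lip P'_sh)^2\le2s(1+Cs)+Cs^2.$$
So $P'_sh$ is $(1+Cs)$-Lipschitz. By \eqref{heat}, it is also within $C\sqrt s$ of $h$. Thus, for all $z'_2\in X'$,
$$d(Fz'_1,Fz'_2)\le d'(z'_1,z'_2)+C\sqrt s.$$

The same arguments apply to $F'$. By Lemma \ref{holder} and its counterpart on $X'$, the maps $F\circ F'$ and $F'\circ F$ move points by at most $C\sqrt t$. Hence $F$ and $F'$ have distortion at most $C\sqrt s$ and $C\sqrt t$-dense images. This proves
$$d_{mGH}(X,X')\le Ct^c\le C(\log_{m+2}\delta^{-1})^{-c}.\qedhere$$
\end{proof}

\end{document}
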